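\documentclass[11pt,letterpaper]{article}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\e}{\varepsilon}
\newcommand{\G}{\Gamma}
\newcommand{\oG}{\overline{\Gamma}}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\renewcommand{\d}{{\rm d}}

\begin{document}

\title{An amenable quotient theorem for hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every non-elementary cubulated hyperbolic group, for instance the free group of rank $2$, has an infinite simple amenable quotient all of whose proper subgroups are locally finite. This amenable relative of Tarski monsters contains every countable locally finite group, and its isomorphic finite subgroups are conjugate. We give applications to elementary amenability, equations in amenable groups, and characters.
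\end{abstract}

\section{Introduction}

Elementary amenable groups are amenable, and amenable groups contain no non-abelian free subgroups. Neither implication can be reversed, as was shown by Grigorchuk \cite{Gri} and Olshanskii \cite{Ols80}, respectively. These two counterexamples belong to two separate traditions of constructing groups.

Olshanskii's example is a ``monster'', an infinite finitely generated group whose proper subgroups are as small as one can wish \cite{Olsbook}. Following Gromov \cite{Gro}, he later obtained monsters as direct limits of small cancellation quotients of hyperbolic groups \cite{Ols93}. Small cancellation also produces finitely generated groups that are divisible \cite{Guba}, are verbally complete \cite{MO}, or have two conjugacy classes \cite{Osi10}. By other means, Ershov and Jaikin-Zapirain \cite{EJ} found residually finite groups in which every finitely generated subgroup is finite or has finite index. As far as we know, whenever the amenability of such a monster has been decided, the answer has been negative. Olshanskii, Osin, and Sapir \cite{OOS} did find an amenable limit of non-elementary hyperbolic groups, but their group is elementary amenable.

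Constructions of amenable groups leave much less freedom. Olshanskii and Osin \cite{OO} proved that every countable amenable group embeds in a finitely generated one, and that the elementary classes of finitely generated groups are unbounded among countable ordinals. They use wreath products, so their groups are far from simple. Infinite finitely generated simple amenable groups were discovered by Juschenko and Monod \cite{JM}. Periodic examples are due to Nekrashevych \cite{Nek}, examples containing a given finitely generated residually finite amenable group to Kionke and Schesler \cite{KS}, and a finitely presented example appeared recently in \cite{OAI}. The groups of \cite{Gri,JM,Nek,KS} come from actions on Cantor sets, and they are full of commuting infinite finitely generated subgroups.

In this paper we show that the small cancellation approach can be made to produce amenable groups. A group is \emph{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex. Examples include free groups, surface groups, and fundamental groups of closed hyperbolic $3$-manifolds. A finitely generated group is \emph{lacunary hyperbolic} if one of its asymptotic cones is an $\mathbb R$-tree.

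\begin{thm}\label{main}
Every non-elementary cubulated hyperbolic group has an infinite quotient $G$ with the following properties.
\begin{enumerate}
\item[(a)] $G$ is amenable.
\item[(b)] Every proper subgroup of $G$ is locally finite, and every countable locally finite group embeds in $G$.
\item[(c)] Every isomorphism between finite subgroups of $G$ is induced by conjugation.
\item[(d)] $G$ is simple and lacunary hyperbolic.
\end{enumerate}
Moreover, there are $2^{\aleph_0}$ pairwise non-isomorphic quotients of this kind.
\end{thm}

Some assumption on the hyperbolic group is needed, since a group with property (T) has no infinite amenable quotients.

Starting with a free group, we obtain an infinite $2$-generated amenable group in which every finite subset generates either a finite subgroup or the whole group. Part (b) is also a tight form of the embedding theorem of \cite{OO} for locally finite groups: they all embed in one finitely generated amenable group that has no other proper subgroups. To the best of our knowledge, the following consequence is new as well.

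\begin{cor}\label{corEA}
There is a $2$-generated amenable group that is not elementary amenable, although all its proper subgroups and proper quotients are locally finite.
\end{cor}

Thus the failure of elementary amenability need not be visible in any proper subgroup, not even through subgroups of large elementary class.

Parts (b) and (c) make $G$ a finitely generated analogue of Hall's universal locally finite group \cite{Hall}. This yields amenable versions of the examples in \cite{Guba,MO}. Recall that $G$ is \emph{verbally complete} if the equation $w(x_1,\dots,x_k)=g$ has a solution in $G$ for every $g\in G$ and every non-trivial element $w$ of a free group.

\begin{cor}\label{corEq}
There is an infinite $2$-generated amenable group $G$ that is verbally complete, in particular divisible, and satisfies $CC=G$ for every non-trivial conjugacy class $C$.
\end{cor}

By a \emph{character} we mean a conjugation invariant positive definite function that equals $1$ at the identity. The groups in Theorem \ref{main} have as few characters as possible.

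\begin{cor}\label{corCh}
There is an infinite $2$-generated amenable group whose only extremal characters are the trivial and the regular one. All its non-trivial ergodic probability measure preserving actions are essentially free.
\end{cor}

We obtain $G$ as a direct limit of cubulated hyperbolic groups. By Agol's theorem \cite{Agol}, such a group virtually splits as an HNN-extension over a quasi-convex subgroup. If a long chain of vertex groups of this splitting generated a finite subgroup, we would have almost invariant sets of the kind found in lamplighter groups. The Dehn filling theorems of Wise \cite{Wise} and Agol, Groves, and Manning \cite[Appendix]{Agol} let us make this subgroup finite while keeping the group non-elementary, hyperbolic, and cubulated. Almost invariance then survives in all further quotients. In particular, we may later destroy the finite index subgroup that produced it.

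To repeat the argument we need small cancellation quotients that remain cubulated (Proposition \ref{sc}). The walls we use are Wise's: hyperplanes are paired antipodally along the relator \cite{Wise04,Wise}. Futer and Wise \cite{FW} cubulate quotients of torsion-free cubulated hyperbolic groups in this way, and Martin and Steenbock \cite{MS} treat free products. We need torsion, and relators that lie almost entirely in a prescribed subgroup, so we give a direct proof.

Our groups do have infinite proper subgroups, and we leave the strongest form of the monster question open.

\begin{prob}
Is there an infinite finitely generated amenable group all of whose proper subgroups are finite?
\end{prob}

\section{Preliminary results}

\paragraph{Cubulated hyperbolic groups.}
We use the basic theory of hyperbolic groups and quasi-convex subgroups as in \cite{BH}. A group is \emph{elementary} if it is finite or virtually $\mathbb Z$. An element $g$ of infinite order in a hyperbolic group lies in a unique maximal elementary subgroup $E(g)$. It consists of all elements conjugating $g^n$ to $g^{\pm n}$ for some $n\ge 1$, and it contains every finite normal subgroup.

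Distances in a CAT(0) cube complex $X$ are measured in its $1$-skeleton. Let $\HH(x,y)$ be the set of hyperplanes separating vertices $x$ and $y$. These are the hyperplanes crossed, once each, by any geodesic from $x$ to $y$. We write $\HH(\alpha)$ for the set of hyperplanes crossed by a geodesic line $\alpha$. The carrier $N(h)$ of a hyperplane $h$ is convex. We write $h^\perp$ for the set of hyperplanes crossing $N(h)$, that is, $h$ and the hyperplanes transverse to it. The complex is \emph{essential} if no halfspace lies in a bounded neighborhood of its hyperplane.

We rely on the following facts about a hyperbolic group $\G$.

\begin{enumerate}
\item[($\bf K_1$)] If $\G$ acts properly and cocompactly on $X$, then a finite index subgroup acts freely with special quotient \cite{Agol}. In particular, the translates of a hyperplane under this subgroup are equal or disjoint, and its sides are not interchanged. Quasi-convex subgroups of $\G$ are separable, and $\G$ is residually finite \cite{HW}. If a finite index subgroup of $\G$ is cubulated, so is $\G$ \cite{BW}.

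\item[($\bf K_2$)] If $\G$ is cubulated, $X$ can be chosen essential \cite{CS}. Hyperplane stabilizers are then quasi-convex and of infinite index. After two cubical subdivisions, every finite subgroup fixes a vertex, and every element of infinite order translates some geodesic line by an even distance \cite{Hag}.

\item[($\bf K_3$)] Let $\G$ act properly and cocompactly on a connected graph. Suppose we are given an invariant family of partitions of the vertex set into two parts, called \emph{walls}. Assume that every edge is cut by exactly one wall, that the edges cut by each wall form a quasi-convex set, and that the number of walls separating two vertices tends to infinity with their distance. Then $\G$ is cubulated \cite{Sag,HrW}.
\end{enumerate}

\begin{defn}
Let $\CC$ be the class of non-elementary cubulated hyperbolic groups without non-trivial finite normal subgroups. We say that a property \emph{can be achieved} in $\G\in\CC$ if, for every finite $B\subset \G$, it holds for some epimorphism $\G\to\oG$ that is injective on $B$ and has $\oG\in\CC$. Images in $\oG$ are marked by a bar.
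\end{defn}

\paragraph{Dehn fillings.}
A collection $\mathcal P=\{P_1,\dots,P_k\}$ of subgroups of $\G$ is \emph{almost malnormal} if $P_i\cap fP_jf^{-1}$ is finite unless $i=j$ and $f\in P_i$. If $\G$ is hyperbolic and the $P_i$ are also quasi-convex, then $\G$ is hyperbolic relative to $\mathcal P$.

A \emph{filling} is the quotient $\oG$ of $\G$ by the normal closure of subgroups $N_i\lhd P_i$. A statement holds for \emph{sufficiently deep} fillings if it holds whenever the $N_i$ avoid a certain finite subset of $\G\setminus\{1\}$.

The \emph{height} of $A\le\G$ is the largest number of distinct cosets $f_iA$ for which $\bigcap f_iAf_i^{-1}$ is infinite. It is finite if $A$ is quasi-convex \cite{GMRS}, and it is $0$ exactly when $A$ is finite.

\begin{thm}\label{fill}
Let $\G$ be a hyperbolic group. In (a) and (b), let $\mathcal P$ be an almost malnormal collection of quasi-convex subgroups.
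\begin{enumerate}
\item[(a)] {\rm\cite{Osi07,GM}} Sufficiently deep fillings are injective on a given finite set. The groups $P_i/N_i$ embed in $\oG$ and form an almost malnormal collection.

\item[(b)] {\rm\cite{Wise,AGM}} If $\G$ is cubulated, there are finite index subgroups $P_i'\le P_i$ such that $\oG$ is hyperbolic and cubulated whenever each $N_i$ has finite index in $P_i'$.

\item[(c)] {\rm\cite[Theorem A.22]{Agol}} Let $A\le \G$ be quasi-convex of height $n\ge1$. There are an almost malnormal collection $\mathcal P$ of quasi-convex subgroups, each having a finite index subgroup conjugate into $A$, and finite index subgroups $P_i''\le P_i$ with the following property. Let $F\subset\G\setminus A$ be finite. For all sufficiently deep fillings with $N_i$ of finite index in $P_i''$, the subgroup $\overline A$ is quasi-convex, has height less than $n$, and misses $\overline F$.
\end{enumerate}
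\end{thm}

The next proposition is the weak separation argument of Agol, Groves, and Manning, carried out inside the class $\CC$.

\begin{prop}\label{finite}
Let $A$ be a quasi-convex subgroup of infinite index in $\G\in\CC$. Then finiteness of $\overline A$ can be achieved.
\end{prop}

\begin{proof}
We use induction on the height $n$ of $A$. The case $n=0$ is trivial. For $n\ge 1$, take $\mathcal P$ from Theorem \ref{fill}(c). Its members have infinite index in $\G$.

Since $\G$ has no non-trivial finite normal subgroups, it contains two non-commensurable elements $y_1,y_2$ that are loxodromic relative to $\mathcal P$ and satisfy $E(y_j)=\langle y_j\rangle$ \cite[Section 3]{AMO}. The collection $\mathcal P\cup\{\langle y_1\rangle,\langle y_2\rangle\}$ is again almost malnormal \cite{Osi06}. Choose elements $a_0,\dots,a_n$ in distinct left cosets of $A$, and put $F=\{a_i^{-1}a_j\mid i\ne j\}$.

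By residual finiteness, there are arbitrarily deep fillings with $N_i$ of finite index in $P_i'\cap P_i''$. Choose one for which (b) and (c) apply to $\mathcal P$, and (a) applies to the enlarged collection, with trivial kernels in the $\langle y_j\rangle$. Then $\oG$ is hyperbolic and cubulated, and the given finite set embeds in it.

The two infinite cyclic subgroups $\langle\bar y_j\rangle$ form an almost malnormal collection. Hence $\oG$ is non-elementary. Also $E(\bar y_1)=\langle \bar y_1\rangle$, so $\oG$ has no non-trivial finite normal subgroups. Thus $\oG\in\CC$.

The subgroup $\overline A$ has index greater than $n$ and height less than $n$. In an infinite group, the height of a finite index subgroup equals its index. So $\overline A$ has infinite index, and the inductive hypothesis applies to it.
\end{proof}

\paragraph{Small cancellation quotients.}
We adapt the usual notion of a suitable subgroup to cube complexes.

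\begin{defn}
Let a hyperbolic group $\G$ act properly and cocompactly on a CAT(0) cube complex $X$. A subgroup $H\le \G$ is \emph{suitable} if it is non-elementary, it normalizes no non-trivial finite subgroup of $\G$, and every hyperplane of $X$ has an infinite $H$-orbit.
\end{defn}

\begin{prop}\label{sc}
Let $H$ be a suitable subgroup of $\G\in\CC$, and let $s\in\G$. Then $\bar s\in\overline H$ can be achieved.
\end{prop}

The rest of this section is devoted to the proof. We assume that $s\notin H$. Subdivision does not affect suitability, so we may assume that $X$ is subdivided as in ($\bf K_2$). Fix a vertex $o$, and an integer $\delta$ such that geodesic triangles in $X$ are $\delta$-slim.

We use Olshanskii's theorem in the following form \cite[Lemmas 6.6 and 6.7]{Ols93}; see also \cite[Sections 4 and 5]{Osi10}. For large $\rho$, the hypothesis below implies his condition $C(\e,\mu,\kappa,c,\rho)$ for the cyclic shifts of $W^{\pm1}$.

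\begin{thm}\label{ols}
Fix a finite generating set of a hyperbolic group $\G$, and constants $\kappa\in(0,1]$, $c\ge0$. For every sufficiently small $\mu>0$ there are $\e,\rho>0$ with the following property.

Let $W$ be a word of length $|W|\ge\rho$ representing $r\in \G$, and let $L$ be the bi-infinite path through $1$ labeled by $\cdots WWW\cdots$. Suppose that $L$ is $(\kappa,c)$-quasi-geodesic. Suppose also that every subpath of $L$ with both ends within $\e$ of a translate $fL$, $f\notin\langle r\rangle$, is shorter than $\mu|W|$. Let $K$ be the normal closure of $r$.

Then $\G/K$ is hyperbolic. Moreover, for $f\in\G$ and $k\in K\setminus\{1\}$, every geodesic from $f$ to $kf$ passes within $\e$ of both ends of a subpath of a translate of $L$ whose length is between $(1-23\mu)|W|$ and $|W|$.
\end{thm}

Given $r\in\G$ of infinite order, fix a geodesic line $\gamma$ in $X$ that $r$ translates by an even distance $\ell$. We call the $\G$-translates of $\gamma$ \emph{axes}, and denote the normal closure of $r$ by $K$. For an axis $\alpha$, put
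$$
\omega_\alpha(x,y)=\#\big(\HH(x,y)\cap\HH(\alpha)\big).
$$
This function of $x$ and $y$ satisfies the triangle inequality.

\begin{lem}\label{relator}
There are an element $g\in H$ of infinite order with $E(g)=\langle g\rangle$, an element $b\in H\setminus\langle g\rangle$, and elements $r\in sH$ with arbitrarily large $\ell$, such that $\G/K$ is hyperbolic and the following conditions hold for some integer $\Lambda$ with $\d(o,bo)+1\le\Lambda\le\ell/1000$.
\begin{enumerate}
\item[($\bf P_1$)] For all distinct axes $\alpha,\beta$, hyperplanes $h$, elements $u\in\G$, and $n\in\mathbb Z$, the numbers $\#(\HH(\alpha)\cap\HH(\beta))$, $\#(\HH(\alpha)\cap h^\perp)$, and $\omega_\alpha(uo,ug^no)$ are at most $\Lambda$.
\item[($\bf P_2$)] For every vertex $x$ and every $k\in K\setminus\{1\}$, some axis $\alpha$ satisfies $\omega_\alpha(x,kx)\ge\ell-\Lambda$.
\item[($\bf P_3$)] If $\d(x,y)\le\d(x,ky)$ for all $k\in K$, then $\omega_\alpha(x,y)\le\ell/2+\Lambda$ for every axis $\alpha$.
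\item[($\bf P_4$)] If more than $\Lambda$ hyperplanes cross both a geodesic and a segment of an axis, then the two come within $2\delta$ of each other.
\end{enumerate}
\end{lem}

\begin{proof}
{\bf The relator.} By \cite[Lemma 3.4]{Ols93}, $H$ contains an element $g$ of infinite order with $E(g)=\langle g\rangle$. In particular, $\langle g\rangle$ is malnormal. Let $\mathcal Z$ be the set of hyperplanes stabilized by a non-trivial power of $g$. The carrier of each of them contains a geodesic joining the two fixed points of $g$ at infinity, so it passes uniformly close to $o$. Hence $\mathcal Z$ is finite.

The $H$-orbits of all hyperplanes, and of the coset $\langle g\rangle\in\G/\langle g\rangle$, are infinite. By B.\,H. Neumann's lemma, there is $b\in H\setminus\langle g\rangle$ with $b\mathcal Z\cap\mathcal Z=\emptyset$. Fix a finite generating set of $\G$ containing $s,b,g$. For integers $m\ge2$ and $N\ge1$, let $r$ be represented by
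$$
W=s\,g^{n_1}\,b\,g^{n_2}\,b\cdots b\,g^{n_m},\qquad n_i=(m+i)N .
$$
Then $|W|\ge m^2N$. Let $L$ be as in Theorem \ref{ols}.

Call the subpaths of $L$ labeled by the $g^{n_i}$ \emph{blocks}. Call the translates of the path $\cdots ggg\cdots$ \emph{lines}; they are oriented and correspond to the cosets $u\langle g\rangle$. We compare $\G$ with $X$ through the quasi-isometry $f\mapsto fo$. For every $D$ we have the following two facts.
\begin{enumerate}
\item[(i)] Distinct lines stay $D$-close only for a bounded time.
\item[(ii)] If a long enough segment of the line $u\langle g\rangle$ is $D$-close to $N(h)$, then $h\in u\mathcal Z$.
\end{enumerate}
The first holds because $E(g)=\langle g\rangle$. For the second, many hyperplanes $g^{-j}u^{-1}h$ meet a fixed ball, so two of them coincide.

Consecutive blocks lie on distinct lines. By (i) and the local-to-global principle, $L$ is $(\kappa,c)$-quasi-geodesic for all large $N$, with $\kappa$ and $c$ independent of $m$ and $N$. It follows that, for large $N$, distinct blocks lie on distinct lines.

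{\bf Pieces.} Let $Y$ be a line, a carrier, or a translate $fL$ with $f\notin\langle r\rangle$. We claim that, for every $D$ and all large $N$,
\begin{equation}\label{piece}
\text{a subpath of $L$ with both ends $D$-close to $Y$ has length at most $20mN$.}
\end{equation}
Otherwise, by quasi-convexity, five consecutive blocks $B_1,\dots,B_5$ are $D'$-close to $Y$, where $D'$ does not depend on $m$, $N$, or $Y$. If $Y$ is a line, this contradicts (i). If $Y$ is a carrier, apply (ii) to two consecutive blocks separated by the letter $b$. Since $g\mathcal Z=\mathcal Z$, this contradicts $b\mathcal Z\cap\mathcal Z=\emptyset$.

Now let $Y=fL$. By (i), each $B_j$ lies on the same line as some block $B_j'$ of $fL$, and it stays close to any other block of $fL$ only for a bounded time. The same is true with $L$ and $fL$ interchanged for $B'_2$ and $B'_3$, which lie between $B_1'$ and $B_5'$. So, for $j=2,3$, the corresponding ends of $B_j$ and $B_j'$ are a bounded distance apart, and $B_3'$ follows $B_2'$ in $fL$.

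The numbers $n_i$ differ by at least $N$, so $B_2$ and $B_2'$ have the same label. After multiplying $f$ on the right by a power of $r$, we may assume that $fB_2=B_2'$, and then $fB_3=B_3'$. Now $f$ preserves two distinct lines, so $f=1$ by malnormality. This contradiction proves (\ref{piece}).

{\bf The constants.} Fix a small $\mu$, then $m>20/\mu$, then $\e$ and $\rho$ from Theorem \ref{ols}, and let $N$ be large. By (\ref{piece}) the theorem applies, so $\G/K$ is hyperbolic. Below, $C$ denotes various constants independent of $\mu,m,\e,N$. The image of $L$ in $X$ is at Hausdorff distance at most $C$ from $\gamma$, and $\ell\ge|W|/C$.

Let $Y\subset X$ be a carrier, an axis other than $\gamma$, or a geodesic from $uo$ to $ug^no$. By (\ref{piece}), the part of $\gamma$ within $2\delta$ of $Y$ has diameter at most an integer $P\le CmN$.

Next, let $Y$ be any geodesic or carrier, and let $M$ hyperplanes cross both $\gamma$ and $Y$. Let $h,h'$ be the first and the last of them along $\gamma$. The segment $\sigma\subset\gamma$ spanned by their edges has length at least $M$. It is a side of a geodesic quadrangle whose other sides lie in $N(h)$, $Y$, and $N(h')$. Vertices of $\sigma$ farther than $P$ from its ends are not within $2\delta$ of these two carriers. Hence, if $M\ge 2P+2$,
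\begin{equation}\label{quad}
\text{$\sigma$ has a subsegment of length $M-2P-2$ within $2\delta$ of $Y$.}
\end{equation}
This gives ($\bf P_1$) and ($\bf P_4$) as soon as $\Lambda\ge3P+2$.

To prove ($\bf P_3$), suppose that $\omega_\gamma(x,y)>\ell/2+4\delta+2P+2$. By (\ref{quad}), there are $a,a'\in\gamma$ with $\d(a,a')=\ell/2+4\delta+1$ that lie within $2\delta$ of vertices $p,p'$, in this order, on a geodesic from $x$ to $y$. Then $\d(p,p')\ge\ell/2+1$. For one of $k=r^{\pm1}$ we have $\d(a,ka')=\ell/2-4\delta-1$, and so $\d(p,kp')\le\ell/2-1$. Hence $\d(x,ky)<\d(x,y)$. Thus ($\bf P_3$) holds if $\Lambda\ge2P+4\delta+2$.

To prove ($\bf P_2$), choose $f\in\G$ with $\d(x,fo)\le C$, and apply the last assertion of Theorem \ref{ols}. We obtain vertices $p,p'$ on a geodesic from $x$ to $kx$, and vertices $a,a'$ at distance $\ell$ on an axis $\alpha$, such that
$$
\d(p,a)+\d(p',a')\le C(\mu|W|+\e+1).
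$$
Since $\omega_\alpha(a,a')=\ell$, the triangle inequality gives ($\bf P_2$) if $\Lambda\ge C(\mu|W|+\e+1)$.

All these lower bounds on $\Lambda$ can be met with $\Lambda/\ell\le C(\mu+1/m)+o(1)$ as $N\to\infty$. This is less than $1/1000$ if $\mu$ was chosen small enough.
\end{proof}

\paragraph{Walls in the quotient.}
Fix $r$ and $\Lambda$ as in Lemma \ref{relator}. We repeatedly use the following observation.

\medskip
\noindent($\ast$)\; {\it If a hyperplane $h$ separates both $x$ and $y$ from an axis $\alpha$, then $\omega_\alpha(x,y)\le\Lambda$.}
\medskip

\noindent Indeed, every hyperplane in $\HH(x,y)\cap\HH(\alpha)$ meets both sides of $h$, so it belongs to $h^\perp$.

Two hyperplanes are \emph{antipodal along} an axis $\alpha$ if they are dual to edges of $\alpha$ whose midpoints are at distance $\ell/2$. Let $\sim$ be the smallest equivalence relation under which antipodal hyperplanes are equivalent and $h\sim kh$ for all $k\in K$. It is $\G$-invariant.

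A \emph{ladder} is a sequence of hyperplanes $h_0,\dots,h_n$, $n\ge0$, together with axes $\alpha_1,\dots,\alpha_n$, such that $h_{i-1}$ and $h_i$ are antipodal along $\alpha_i$ and $\alpha_i\ne\alpha_{i+1}$.

If $h\sim h'$, then there is a ladder from $h$ to $kh'$ for some $k\in K$. To see this, note that antipodality is $K$-invariant, so there is a chain of antipodal steps from $h$ to a $K$-translate of $h'$. In a shortest such chain no two consecutive steps use the same axis, because two such steps end at a $K$-translate of their starting hyperplane.

Given a ladder, choose vertices $u_i\in\alpha_i\cap N(h_{i-1})$ and $v_i\in\alpha_i\cap N(h_i)$ with $\d(u_i,v_i)=\ell/2$. Put
$$
S_i=\HH(u_i,v_i)\setminus\big(h_{i-1}^\perp\cup h_i^\perp\cup\HH(\alpha_{i-1})\cup\HH(\alpha_{i+1})\big),
$$
omitting undefined terms. By ($\bf P_1$), $\#S_i\ge\ell/2-4\Lambda$.

\begin{lem}\label{ladder}
Consider a ladder as above, and vertices $x\in N(h_0)$ and $y\in N(h_n)$.
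\begin{enumerate}
\item[(a)] Every hyperplane of $S_i$ separates $x$ and all $\alpha_j$, $j<i$, from $y$ and all $\alpha_j$, $j>i$.
\item[(b)] For every axis $\alpha$ we have $\omega_\alpha(x,y)\le\ell/2+6\Lambda$. If $\alpha$ is none of the $\alpha_i$, then $\omega_\alpha(x,y)\le5\Lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
For $e\in S_i$, let $e^-$ and $e^+$ be its sides containing $u_i$ and $v_i$, respectively. By the definition of $S_i$,
$$
N(h_{i-1})\cup\alpha_{i-1}\subseteq e^-,\qquad N(h_i)\cup\alpha_{i+1}\subseteq e^+.
$$
If $i<n$, then by ($\bf P_1$) there is $e_1\in S_{i+1}\setminus e^\perp$. The carrier $N(e_1)$ meets $\alpha_{i+1}$ and is not crossed by $e$, so $N(e_1)\subseteq e^+$. Likewise $N(e)\subseteq e_1^-$. Hence $e_1^+\subseteq e^+$. By descending induction on $i$, the side $e^+$ contains $y$ and all $\alpha_j$ with $j>i$. The other half of (a) is symmetric.

To prove (b), for every $i$ with $\alpha_i\ne\alpha$ choose $e_i\in S_i\setminus\HH(\alpha)$. Let $j$ be the largest such index with $\alpha\subseteq e_j^+$, and let $j=0$ if there is none. Let $j'$ be the least index greater than $j$ with $\alpha_{j'}\ne\alpha$, and let $j'=n+1$ if there is none. Then either $j'=j+1$, or $j'=j+2$ and $\alpha=\alpha_{j+1}$.

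By (a) and ($\ast$), we have $\omega_\alpha(x,u_j)\le\Lambda$ if $j\ge1$, and $\omega_\alpha(v_{j'},y)\le\Lambda$ if $j'\le n$. Put $v_0=x$ and $u_{n+1}=y$. By ($\bf P_1$), $\omega_\alpha(v_i,u_{i+1})\le\Lambda$ for all $i$, and $\omega_\alpha(u_i,v_i)\le\Lambda$ unless $\alpha_i=\alpha$. Adding up along the ladder gives at most $5\Lambda$ if $j'=j+1$, and at most $\ell/2+6\Lambda$ otherwise.
\end{proof}

Call a pair of vertices $(x,y)$ \emph{reduced} if $\omega_\alpha(x,y)\le\ell/2+6\Lambda$ for all axes $\alpha$.

\begin{lem}\label{sep}
If $(x,y)$ is reduced, then at least half of the hyperplanes in $\HH(x,y)$ are equivalent to no other member of $\HH(x,y)$.
\end{lem}

\begin{proof}
Order $\HH(x,y)$ along a geodesic $q$ from $x$ to $y$. Put $O_\alpha=\HH(x,y)\cap\HH(\alpha)$, and call an axis $\alpha$ \emph{long} if $\#O_\alpha\ge\ell/2-7\Lambda$.

Suppose that $h\sim h'$ are distinct members of $\HH(x,y)$. Let $z\in N(h)$ and $z'\in N(h')$ be the ends of the part of $q$ strictly between their edges. Take a ladder from $h$ to $kh'$, $k\in K$. We claim that $n\ge1$ and
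\begin{equation}\label{first}
\omega_{\alpha_1}(z,z')\ge\ell/2-7\Lambda.
\end{equation}
If $k=1$, then $n\ge1$, and $S_1\subseteq\HH(z,z')$ by Lemma \ref{ladder}(a). This gives (\ref{first}).

If $k\ne1$, take an axis $\alpha$ with $\omega_\alpha(z',kz')\ge\ell-\Lambda$. The pair $(z,z')$ is reduced by assumption, and $(z,kz')$ is reduced by Lemma \ref{ladder}(b). So $\omega_\alpha(z,z')$ and $\omega_\alpha(z,kz')$ are both at least $\ell/2-7\Lambda$. By Lemma \ref{ladder}(b) again, $\alpha=\alpha_j$ for some $j$. If $j=1$, we are done. If $j>1$, every $e\in S_1$ separates $z$ from $\alpha$, so by ($\ast$) it does not separate $z'$ from $\alpha$. Hence $S_1\subseteq\HH(z,z')$, and (\ref{first}) follows.

Thus $\alpha_1$ is long and $h\in O_{\alpha_1}$. Moreover, all but at most $13\Lambda$ members of $O_{\alpha_1}$ lie strictly between $h$ and $h'$. So $h$ is among the first $13\Lambda$ or the last $13\Lambda$ members of $O_{\alpha_1}$.

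It remains to count the long axes. For a long axis $\alpha$, let $I_\alpha$ be the interval of those $e\in\HH(x,y)$ that have more than $\Lambda$ members of $O_\alpha$ before them and more than $\Lambda$ after them. By ($\ast$), every such $e$ crosses $\alpha$. Also $\#I_\alpha\ge\ell/2-11\Lambda\ge\ell/3$.

By ($\bf P_1$), the intervals of two distinct axes share at most $\Lambda$ elements. Among three intervals with a common element, one is covered by the other two. So no element lies in three of the $I_\alpha$, and there are at most $6\d(x,y)/\ell$ long axes. They account for at most $26\Lambda\cdot6\d(x,y)/\ell\le\d(x,y)/2$ hyperplanes $h$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sc}]
Let $\oG=\G/K$. This group is hyperbolic, and $\bar s\in\overline H$ because $r\in sH$. By ($\bf P_2$), non-trivial elements of $K$ move every vertex by at least $\ell-\Lambda$. So for large $\ell$ the map $\G\to\oG$ is injective on a given finite set. The group $\oG$ acts properly and cocompactly on the quotient $\overline X$ of the $1$-skeleton of $X$ by $K$.

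{\bf $\oG$ is cubulated.} For an equivalence class $\mathcal W$ of hyperplanes, put
$$
\pi(x,y)=\#(\HH(x,y)\cap\mathcal W)\bmod2.
$$
This is a $K$-invariant cocycle. Hence $k\mapsto\pi(x,kx)$ is a homomorphism $K\to\mathbb Z/2$ that does not depend on $x$. It vanishes on every conjugate of $r$, because the hyperplanes crossing a segment of length $\ell$ of an axis come in antipodal pairs. So the homomorphism is trivial.

Therefore $\pi$ divides the vertices of $\overline X$ into two parts, and this wall cuts exactly the images of edges dual to members of $\mathcal W$. The family of these walls is invariant, and every edge is cut by exactly one of them. By Lemma \ref{sep},
\begin{equation}\label{lin}
\text{if $(x,y)$ is reduced, then at least $\d(x,y)/2$ walls separate $\bar x$ and $\bar y$.}
\end{equation}
By ($\bf P_3$), any two vertices of $\overline X$ have a reduced pair of lifts at the same distance. So the number of walls separating them is at least half their distance.

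Now take two edges cut by the same wall. We can choose an endpoint of each, and lift them to $x\in N(h_0)$ and $y\in N(h_n)$ for some ladder. Let $q$ be a geodesic from $x$ to $y$. By Lemma \ref{ladder}(b), every pair of vertices of $q$ is reduced. By (\ref{lin}), the image $\bar q$ therefore shrinks distances by a factor of at most $2$, so it is a quasi-geodesic.

By Lemma \ref{ladder}(a) and ($\bf P_4$), $q$ has a vertex $w_i$ within $2\delta$ of the segment $[u_i,v_i]\subset\alpha_i$. Put $w_0=x$ and $w_{n+1}=y$. Every vertex of $q$ lies between $w_i$ and $w_{i+1}$ for some $i$, and both of these are within $\ell/2+2\delta$ of the convex set $N(h_i)$. Thus $\bar q$ stays within $\ell/2+4\delta$ of the edges cut by the wall. Since $\overline X$ is hyperbolic, these edges form a quasi-convex set. By ($\bf K_3$), $\oG$ is cubulated.

{\bf $\oG$ belongs to $\CC$.} By ($\bf P_1$), $\omega_\alpha(o,g^no)\le\Lambda$ and $\omega_\alpha(o,bg^no)\le2\Lambda$ for all $\alpha$ and $n$. So ($\bf P_2$) shows that $\bar g$ has infinite order and $\bar b\notin\langle\bar g\rangle$. It suffices to prove that $E(\bar g)=\langle\bar g\rangle$, since then $\oG$ is non-elementary and has no non-trivial finite normal subgroups.

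Let $\bar z\in E(\bar g)$, and choose its lift $z$ with $\d(o,zo)$ minimal. For arbitrarily large $n$ we have $zg^n=kg^{n'}z$ with $n'=\pm n$ and $k\in K$. Join $g^{n'}zo$ to its $k$-translate through the vertices
$$
g^{n'}zo,\quad g^{n'}o,\quad o,\quad zo,\quad zg^no.
$$
Let $\alpha$ be any axis. The second and fourth steps each contribute at most $\Lambda$ to $\omega_\alpha$. The first and third each contribute at most $\ell/2+\Lambda$, by ($\bf P_3$).

If $\d(o,g^no)>\Lambda+2\d(o,zo)$, some hyperplane of $\HH(o,g^{n'}o)$ crosses neither $\alpha$ nor the first or third step. It separates one of these two steps from $\alpha$, so by ($\ast$) that step contributes at most $\Lambda$. The total is at most $\ell/2+4\Lambda<\ell-\Lambda$. By ($\bf P_2$), $k=1$, and so $z\in E(g)=\langle g\rangle$.
\end{proof}

\section{Proof of the main theorem}

\paragraph{The construction.}
We use three kinds of quotients. The first is responsible for amenability. Given a finite subset $S$ of a group, call a finitely supported probability measure $\nu$ on the group \emph{$(S,\e)$-invariant} if $\|\nu s-\nu\|_1\le\e$ for all $s\in S$. Such measures push forward to quotients. A group generated by $S$ is amenable if it has such a measure for every $\e>0$.

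\begin{lem}\label{folner}
Let $\G\in\CC$, let $S\subset\G$ be finite, and let $\e>0$. Then the existence of an $(\overline S,\e)$-invariant measure on $\oG$ can be achieved.
\end{lem}

\begin{proof}
We first find a finite index subgroup of $\G$ that is an HNN-extension over a quasi-convex subgroup. Take an essential complex $X$, a finite index subgroup $\G'$ as in ($\bf K_1$), and a hyperplane $h$. The action of $\G'$ on the tree dual to $\G'h$ gives a splitting over the quasi-convex subgroup $C={\rm Stab}_{\G'}(h)$. If this is an HNN-extension, we are done.

Otherwise $\G'=V_1*_CV_2$. Here $C\ne V_i$, since equality would make $C$ act cocompactly on a side of $h$. As $C$ is separable, $\G'$ has a finite quotient in which the image of $C$ is a proper subgroup of the images of both $V_i$. The kernel acts on the tree with a finite quotient graph all of whose vertices have degree at least $2$. This graph contains a cycle, and any edge of the cycle gives the required splitting.

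So let $\G''$ be a finite index subgroup of $\G$ that is an HNN-extension over a quasi-convex subgroup, with base $V$ and stable letter $t$. Consider the map $\G''\to\mathbb Z/n$ that kills $V$ and sends $t$ to $1$. Its kernel is an HNN-extension over the same subgroup with base
$$
A_n=\langle t^iVt^{-i}\mid 0\le i<n\rangle .
$$
Hence $A_n$ is quasi-convex \cite[Proposition 1.2]{Bow}, and it has infinite index. By Proposition \ref{finite}, we can make $\overline A_n$ finite.

Let $\eta$ be the uniform measure on $\overline A_n$, and let $T$ be a set of representatives of the right cosets of $\G''$ in $\G$. Put
$$
p=\frac1n\sum_{i=0}^{n-1}\eta\,\bar t^{\,i},\qquad \nu=\frac1{\#T}\sum_{c\in T}p\,\bar c .
$$
Then $p\bar v=p$ for $v\in V$, and $\|p\bar t-p\|_1\le2/n$.

For $c\in T$ and $s\in S$, write $cs=f_{c,s}c'$ with $f_{c,s}\in\G''$ and $c'\in T$. For fixed $s$, the map $c\mapsto c'$ is a permutation of $T$. Each $f_{c,s}$ is a product of elements of $V$ and at most $M$ letters $t^{\pm1}$, where $M$ does not depend on $n$. Therefore $\|\nu\bar s-\nu\|_1\le2M/n$, which is at most $\e$ for large $n$.
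\end{proof}

The second kind of quotient controls subgroups.

\begin{lem}\label{dich}
Let $H$ be a subgroup of $\G\in\CC$. Then it can be achieved that $\overline H$ is finite or equal to $\oG$.
\end{lem}

\begin{proof}
Fix a finite generating set $S$ of $\G$. We use induction on the number of its elements outside $H$. If there are none, then $H=\G$. Otherwise, let $\G$ act properly and cocompactly on an essential complex $X$. If $H$ is suitable, apply Proposition \ref{sc} to an element of $S\setminus H$, and use the inductive hypothesis.

If $H$ is not suitable, then by Proposition \ref{finite} it is enough to find a quasi-convex subgroup of infinite index containing $H$. There are three cases.
\begin{itemize}
\item If $H$ is elementary, we take $H$ itself.
\item If $H$ normalizes a finite subgroup $F\ne1$, we take the normalizer of $F$. It is quasi-convex because the centralizer of $F$ is. It has infinite index, since otherwise the finitely many conjugates of $F$ would generate a finite normal subgroup, by Dietzmann's lemma.
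\item If $H$ has a finite orbit of hyperplanes, we take the stabilizer of this orbit. It is a finite extension of a finite intersection of hyperplane stabilizers, so ($\bf K_2$) applies.
\end{itemize}
This completes the proof.
\end{proof}

The third kind controls finite subgroups. As in \cite{Osi10}, we adjoin a new generator and then absorb it by small cancellation.

\begin{lem}\label{ext}
Let $\G\in\CC$. Each of the following can be achieved.
\begin{enumerate}
\item[(a)] A given finite group embeds in $\oG$.
\item[(b)] A given isomorphism between finite subgroups of $\G$ is induced by conjugation in $\oG$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a) we add generators of the finite group one at a time. So suppose that a finite group $F$ is generated by a subgroup $C$, already embedded in $\G$, and one more element $y$. Put $\G^*=\G*_CF$. For (b), let $\G^*$ be the HNN-extension of $\G$ along the given isomorphism, with stable letter $y$. In both cases $\G^*=\langle\G,y\rangle$ is hyperbolic, because the edge group is finite.

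Take an essential complex $X$ for $\G$ in which finite subgroups fix vertices. In the Bass--Serre tree of $\G^*$, replace each vertex stabilized by a conjugate of $\G$ with a copy of $X$. Attach the edges equivariantly at vertices fixed by their stabilizers. The result is a CAT(0) cube complex on which $\G^*$ acts properly and cocompactly.

We check that $\G$ is suitable in $\G^*$. It fixes exactly one vertex $v$ of the tree. A finite subgroup normalized by $\G$ has a non-empty $\G$-invariant fixed subtree, which must contain $v$. So this subgroup lies in $\G$ and is trivial. In particular, $\G^*\in\CC$. Hyperplanes in the copy of $X$ at $v$ have infinite $\G$-orbits because $X$ is essential. The stabilizer in $\G$ of any other hyperplane fixes an edge of the tree, so it is finite.

Now apply Proposition \ref{sc} to $\G\le\G^*$ and $s=y$, adding $F$ to the given finite set in case (a). The resulting group is a quotient of $\G$ with the required property.
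\end{proof}

Let $\G$ be a non-elementary cubulated hyperbolic group, and let $\G_0$ be its quotient by the maximal finite normal subgroup. Since $\G$ is virtually torsion-free, $\G_0\in\CC$ by ($\bf K_1$). Fix a finite generating set $S$ of $\G_0$, and use the same letter for its images. Consider the following countably many tasks.

\begin{enumerate}
\item[($\bf T_1$)] For $n\ge1$: create an $(S,1/n)$-invariant measure.
\item[($\bf T_2$)] For a finite set of words in $S^{\pm1}$: make the subgroup it generates finite or equal to the whole group.
\item[($\bf T_3$)] For a finite group: embed it.
\item[($\bf T_4$)] For two tuples of words of the same length: if they list the elements of two finite subgroups, and matching their entries defines an isomorphism, make the tuples conjugate. Otherwise do nothing.
\end{enumerate}

Arrange the tasks in a sequence in which each occurs infinitely often. We define epimorphisms $\G_0\to\G_1\to\cdots$ between groups of $\CC$ by induction.

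Suppose that $\G_i$ is defined and that its Cayley graph with respect to $S$ is $\delta_i$-hyperbolic, $\delta_i\ge 1$. Choose $\rho_i\ge i\delta_i$, larger than all previous $\rho_j$, so that the ball of radius $\rho_i$ contains all the finite subgroups created so far by tasks ($\bf T_3$). By Lemmas \ref{folner}--\ref{ext}, the $i$-th task can be performed by an epimorphism $\G_i\to\G_{i+1}$ that is injective on this ball. Let $G$ be the direct limit. The ball of radius $\rho_i$ in $\G_i$ embeds in $G$.

\paragraph{The proof.}
We now read off the properties of $G$.

\begin{proof}[Proof of Theorem \ref{main}]
By ($\bf T_1$), $G$ has $(S,1/n)$-invariant measures for all $n$. This proves (a). By ($\bf T_3$) and the choice of the $\rho_i$, the group $G$ contains every finite group. In particular, it is infinite.

Let $\theta\colon C\to D$ be an isomorphism between finite subgroups of $G$. Choose words representing the elements $c$ and $\theta(c)$ for $c\in C$. The finitely many relations in the two multiplication tables hold in $\G_i$ for all large $i$, and elements distinct in $G$ are distinct in $\G_i$. So the corresponding task ($\bf T_4$) is eventually performed. This proves (c).

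By ($\bf T_2$), every finitely generated subgroup of $G$ is finite or equal to $G$. Hence all proper subgroups are locally finite. Conversely, let $F$ be the union of a chain of finite groups $F_1\le F_2\le\cdots$. Suppose that $F_n$ is embedded in $G$. Take any embedding of $F_{n+1}$. By (c), a conjugate of it extends the given embedding of $F_n$. In the limit we obtain an embedding of $F$. This proves (b).

Since $G$ is not cyclic, it is periodic by (b). By (c), elements of the same order are conjugate. Let $N$ be a non-trivial normal subgroup. It contains an element of some prime order $p$, and hence all elements of order $p$. So it contains every subgroup of $G$ isomorphic to an alternating group of degree at least $\max\{5,p\}$. Therefore $N$ has elements of every finite order, and $N=G$.

The injectivity radius of $\G_i\to\G_{i+1}$ is at least $i\delta_i$. So $G$ is lacunary hyperbolic by \cite[Theorem 1.1]{OOS}. This proves (d).

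Finally, insert the following choice between any two tasks. Take an element $x$ of infinite order in the current group. By Proposition \ref{finite}, we may pass to a quotient in which $x^n=1$ for some $n\ge1$. Alternatively, we may keep the current group and enlarge the next radius so that $x^n$ survives in $G$. Different sequences of choices give different normal subgroups of $\G_0$. A countable group is a quotient of $\G_0$ in only countably many ways, so we obtain $2^{\aleph_0}$ isomorphism classes.
\end{proof}

\section{Applications}

In this section, $G$ is a quotient of the free group of rank $2$ given by Theorem \ref{main}. Recall that $G$ is periodic, contains all finite groups, and has exactly one conjugacy class of elements of each finite order.

\paragraph{Elementary amenability.}
Periodic elementary amenable groups are locally finite, by a theorem of Chou \cite{Cho}.

\begin{proof}[Proof of Corollary \ref{corEA}]
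The group $G$ is periodic, finitely generated, and infinite, so it is not elementary amenable. Its proper subgroups are locally finite, and its only proper quotient is trivial.
\end{proof}

In the terminology of \cite{OO}, all proper subgroups of $G$ have elementary class at most $1$. Note also that $G$ has no two commuting infinite finitely generated subgroups, in contrast to the groups of \cite{Gri,JM,Nek,KS}.

\paragraph{Equations.}
Since conjugacy in $G$ is determined by order, it is enough to solve equations in finite groups.

\begin{proof}[Proof of Corollary \ref{corEq}]
Let $w\ne1$ be an element of a free group $F$ of finite rank, and let $g\in G$ have order $n$. For every prime $p$, the group $F$ is residually a finite $p$-group, so $w$ has arbitrarily large order in finite $p$-quotients. Factoring out a central subgroup of order $p$ divides this order by at most $p$. Hence every power of $p$ occurs as the order of $w$ in a finite quotient.

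Taking a direct product, we find a homomorphism from $F$ to a finite group under which $w$ has order $n$. Embed this finite group in $G$. After a conjugation, the image of $w$ is $g$.

Now let $C$ be the class of elements of order $m\ge2$. Then $C=C^{-1}$, so $1\in CC$. For every $n\ge2$, some finite group contains two elements of order $m$ whose product has order $n$ \cite{Mil}. So the conjugation invariant set $CC$ contains elements of all orders, and $CC=G$.
\end{proof}

\paragraph{Characters.}
Let $\chi$ be a character of a group. We can write $\chi(g)=\tau(\pi(g))$, where $\pi$ is a unitary representation and $\tau$ is a tracial state on the algebra it generates. For a finite subgroup $V$, let $\chi(V)$ be the average of $\chi$ over $V$. This is the trace of the projection onto the $V$-invariant vectors. Hence $0\le\chi(V')\le\chi(V)$ whenever $V\le V'$. If $t$ normalizes $V$, then also
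\begin{equation}\label{coset}
\Big|\frac1{\#V}\sum_{v\in V}\chi(tv)\Big|\le\chi(V).
\end{equation}

\begin{proof}[Proof of Corollary \ref{corCh}]
Let $\chi$ be a character of $G$, and let $\chi_n$ be its value on elements of order $n\ge2$. Put $V_{n,k}=(\mathbb Z/n)^k$, embedded in $G$. As $k\to\infty$, the proportion of elements of order $n$ in $V_{n,k}$ tends to $1$. So $\chi(V_{n,k})\to\chi_n$, and in particular $0\le\chi_n\le1$.

Extend $V_{n,k}$ by an involution $t$ acting by inversion. All elements of $tV_{n,k}$ are involutions, so (\ref{coset}) gives $\chi_2\le\chi_n$.

For the reverse inequality, if $n$ is even we use $V_{2,k}\le V_{n,k}$. If $n$ is odd, let $V$ be a large finite vector space over a field of characteristic $2$ that contains a primitive $n$-th root of unity. Let $t$ have order $n$ and act as multiplication by this root. All elements of $tV$ have order $n$, so (\ref{coset}) gives $\chi_n\le\chi_2$.

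Thus $\chi$ equals a constant $c\in[0,1]$ on $G\setminus\{1\}$. In other words, it is a convex combination of the trivial and the regular character.

The statement about actions follows as in \cite{DM}. Let $G$ act ergodically on a standard probability space $(\Omega,\mu)$, with orbit relation $R$. The function $g\mapsto\mu({\rm Fix}(g))$ is a character, and it is a matrix coefficient of the representation on $L^2(R)$. If $c=0$, the action is essentially free. If $c>0$, then $L^2(R)$ has a non-zero invariant vector, so finite orbits have positive measure. These orbits are fixed points, since $G$ is infinite and simple. By ergodicity, the action is trivial.
\end{proof}

\end{document}
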